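\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{parskip}
\usepackage{geometry}
\usepackage{hyperref}

\makeatletter
\def\thm@space@setup{\thm@preskip=\parskip \thm@postskip=0pt}
\makeatother
\theoremstyle{plain}
\newtheorem{theorem}{THEOREM}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Prob}[1]{\mathbb{P}\left(#1\right)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Cinf}{\mathcal{C}_\infty}
\renewcommand{\subset}{\subseteq}

\begin{document}
\title{\textbf{Frozen percolation on $\Z^d$:\\ recovery in four and more dimensions}}
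\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In frozen percolation, edges open at random times, and components are removed when they become infinite. No such process exists on $\Z^2$, where a barely supercritical infinite component cuts the lattice into finite pieces. We show that this obstruction is absent on $\Z^d$ for every $d\ge 4$: removing the infinite component shortly after the critical time moves the critical point by an arbitrarily small amount. This was previously known for $d\ge 11$, using the lace expansion. It follows that self-destructive percolation recovers, and that the complement of the infinite component percolates for some supercritical parameters, in all these dimensions. We also show that frozen percolation exists and is unique on $\Z^d$, $d\ge4$, when freezing is permitted along a suitable sequence of times decreasing to the critical point. The proof needs continuity of the phase transition, but nothing about critical exponents. It combines a fluctuation bound for the set where large components almost touch with the Hex theorem on a random three-dimensional slice.
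\end{abstract}

\section{Introduction}

\emph{Frozen percolation} describes a graph which grows by the random addition of edges, and from which a component is withdrawn once it becomes too large. Aldous \cite{Aldous} constructed the process on the $3$-regular tree, with `too large' meaning infinite. There, and in the mean-field models of R\'ath \cite{Rath} and Yeo \cite{Yeo}, the graph \emph{recovers}: what remains after a large component has been removed is still almost critical, so the next one appears without delay. This is the mechanism behind self-organised criticality in these models. It fails on the square lattice, and our aim is to show that it operates at the critical time on $\Z^d$ for all $d\ge 4$.

Give the nearest-neighbour edges $e$ of $\Z^d$ independent labels $U_e$, uniform on $[0,1]$, and let $\G(p)$ be the graph of edges with $U_e\le p$. We write $\Cinf(p)$ for the set of vertices in infinite components of $\G(p)$, and $\cL_n(p)$ for the set of vertices in components of size at least $n$. As usual, $\theta(p):=\Prob{0\in\Cinf(p)}$ and $p_c:=\inf\{p:\theta(p)>0\}$.

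\begin{definition}\label{defnFP}
Let $\Xi\subset[0,1]$. A \emph{frozen percolation process with freezing times $\Xi$} is a map $\tau:\Z^d\to\Xi\cup\{\infty\}$ with the following property. For each $t\in\Xi$, the set $\{x:\tau(x)=t\}$ is the union of the infinite components of the subgraph of $\G(t)$ induced on the \emph{alive} vertices $\{x:\tau(x)\ge t\}$.
\end{definition}

Aldous's model corresponds to $\Xi=[0,1]$. If $\Xi$ is well-ordered, then $\tau$ can be constructed by recursion. The difficulty arises when freezing times accumulate at $p_c$ from above, since there is then no first step. Our first result shows that the outcome depends on the dimension.

\begin{theorem}\label{FPthm}
Let $d\ge4$. There is a sequence $t_1>t_2>\cdots$ converging to $p_c$ such that, almost surely, there is exactly one frozen percolation process on $\Z^d$ with freezing times $\{t_1,t_2,\ldots\}$. In this process, an infinite component is frozen at every time $t_j$.

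When $d=2$, for any sequence $t_1>t_2>\cdots$ converging to $p_c$, there is almost surely no such process.
\end{theorem}

The planar statement is an argument of Benjamini and Schramm, included for comparison. The statement for $d\ge 4$ rests on our main theorem.

\begin{theorem}\label{recoverythm}
Let $d\ge4$ and $q\in(p_c,1]$. There exist $p\in(p_c,q)$ and $n\in\N$ with the following property. Let $\G'$ be any random graph with the same law as $\G(q)$, coupled with the labels in an arbitrary way. Then almost surely $\G'$ contains an infinite path which avoids $\cL_n(p)$, and hence avoids $\Cinf(p)$.
\end{theorem}

Taking $\G'$ independent of the labels, we see that the critical point of the graph $\Z^d\setminus\Cinf(p)$ tends to $p_c$ as $p\downarrow p_c$.

\subsection{Background}

\subsubsection{Frozen percolation and forest fires on lattices}

Benjamini and Schramm observed that Aldous's process does not exist on $\Z^2$; see \cite[\S5.1]{Aldous} and \cite[\S3]{BT}. Existence on $\Z^d$ for $d\ge3$ is open, as it is for the \emph{forest fire}, in which infinite components lose their edges and then regrow. R\'ath, Sz\H{o}ke and Yeo \cite{RSY} review these problems, and identify recovery as the first step of a construction. Restricted sets of freezing times, as in Definition \ref{defnFP}, were studied on trees by R\'ath, Swart and Sz\H{o}ke \cite{RSS}.

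Van den Berg and Brouwer \cite{BB} isolated the question of recovery in their model of \emph{self-destructive percolation}. Starting from $\G(p)$, close all edges of the infinite component, and then open each closed edge independently with probability $\delta$. Let $\theta(p,\delta)$ be the probability that the origin now lies in an infinite component. They conjectured that in the plane there is a $\delta>0$ for which $\theta(p,\delta)=0$ for all $p>p_c$, and this was proved by Kiss, Manolescu and Sidoravicius \cite{KMS}.

The work closest to ours is that of Ahlberg, Duminil-Copin, Kozma and Sidoravicius \cite{ADKS}, who proved recovery in high dimensions. They use the mean-field one-arm estimate of Kozma and Nachmias \cite{KN}, which applies to the nearest-neighbour lattice for $d\ge11$ by \cite{FvdH}, and is not expected to hold below dimension six. Recovery on non-amenable graphs is treated in \cite{AST}.

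\subsubsection{The complement of the infinite component}

Let $p_{\mathrm{fin}}$ be the supremum of those $p$ for which the subgraph of the lattice induced on $\Z^d\setminus\Cinf(p)$ has an infinite component. Grimmett, Holroyd and Kozma \cite{GHK} proved that $p_{\mathrm{fin}}>p_c$ in high dimensions, and raised the question for all $d\ge3$. Bock, Damron, Newman and Sidoravicius \cite{BDNS} proved it for $d\ge10$.

Theorem \ref{recoverythm} settles both of these problems for $d\ge 4$. It also applies to \emph{$N$-frozen percolation} \cite{BLN}, in which each edge $e$ opens at time $U_e$ unless one of its endpoints is frozen, and a component freezes when its diameter reaches $N$.

\begin{corollary}\label{maincor}
Let $d\ge4$.
\begin{itemize}
\item[(a)] We have $p_{\mathrm{fin}}>p_c$.
\item[(b)] For every $\delta\in(0,1]$, we have $\lim_{p\downarrow p_c}\theta(p,\delta)=\theta\big(p_c+\delta(1-p_c)\big)>0$.
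\item[(c)] For every $q\in(p_c,1]$ there is $p\in(p_c,q)$ such that, with probability tending to one as $N\to\infty$, some vertex of $[-2N,2N]^d$ freezes during $(p,q]$ in $N$-frozen percolation.
\end{itemize}
\end{corollary}

Part (c) contrasts with Kiss's theorem \cite{Kiss} for the planar triangular lattice, where freezing in such a box is confined to the near-critical window.

\subsubsection{Results that we use}

Distances and diameters are measured in the maximum norm $\|\cdot\|$. We need one recent result.

\begin{theorem}[\cite{OpenAI}]\label{ctythm}
For bond percolation on $\Z^d$, $d\ge2$, we have $\theta(p_c)=0$.
\end{theorem}

Equivalently,
\begin{equation}\label{eq:thetan}
\theta_n:=\Prob{0\in\cL_n(p_c)}\to0\quad\text{as }n\to\infty.
\end{equation}
Since $\theta$ is right-continuous, it also follows that $\theta(p)\to0$ as $p\downarrow p_c$. The reference \cite{OpenAI} is a 2026 preprint. We use only the statement above, so our arguments apply independently of it in any dimension $d\ge4$ where $\theta(p_c)=0$.

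Everything else is classical. We use the BK inequality, uniqueness of the infinite component, and the following two facts; see \cite[Theorems 5.4 and 7.61]{Grimmett}.

\begin{prop}\label{classicalprop}
\begin{itemize}
\item[(a)] For $p<p_c$, the diameter of the component of the origin in $\G(p)$ has an exponential tail.
\item[(b)] For $q>p_c$, with probability tending to one as $r\to\infty$, the restriction of $\G(q)$ to $[-r,r]^d$ has a component of diameter $2r$, and no other component of diameter at least $r$.
\end{itemize}
\end{prop}

We also use the three-player Hex theorem \cite{Gale}. The form below follows from the discrete one by using finer and finer grids and taking a Hausdorff limit.

\begin{prop}\label{hexprop}
Suppose $[0,1]^3$ is the union of closed sets $F_1,F_2,F_3$. Then, for some $i$, a connected subset of $F_i$ meets both of the faces $\{u_i=0\}$ and $\{u_i=1\}$.
\end{prop}

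\subsection{Discussion}

\subsubsection{Why four dimensions?}

Here is the idea of the proof. Recovery can only fail if large near-critical components form walls, which are sets of dimension at least $d-1$. Just below $p_c$ all components are finite, so a very large wall must be a patchwork of different components. The seams of this patchwork have dimension at least $d-2$, and along them two different large components almost touch. A box of side $s$ which is crossed by a seam should therefore contain order $s^{d-2}$ such \emph{contacts}.

On the other hand, the fluctuation argument of Aizenman, Kesten and Newman \cite{AKN}, in the form given by Gandolfi, Grimmett and Russo \cite{GGR}, limits the number of contacts between two given families of components to the square root of the volume they occupy. By \eqref{eq:thetan} this is $o(s^{d/2})$. The two estimates are incompatible when $d-2\ge d/2$, that is, when $d\ge4$.

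Two problems have to be overcome. First, we have no useful bound on the number of components crossing a box, or on correlations below the correlation length. We deal with this by treating many boxes at once, and counting only components far larger than the boxes. These are so few that we can afford to list them. Second, walls and seams may be very irregular. We avoid describing them by working in a randomly bent three-dimensional slice, where a seam is just a path. This averaging is in the spirit of the deformation theorem of Federer and Fleming \cite{FF}.

\subsubsection{What remains open}

We do not construct Aldous's process. In Theorem \ref{FPthm}, an infinite component may survive until the next time $t_j$, and taking $\Xi=[0,1]$ would require control of recovery at all later times too.

We also do not treat $d=3$. There the contact set is predicted to have dimension $1/\nu\approx1.14$, where $\nu$ is the correlation length exponent. This exceeds $d-2$, so one should not expect to exclude seams just by counting contacts.

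\subsection{Outline of paper}

In Section \ref{contactsection} we show that boxes with many contacts are rare, in a sense strong enough for a Peierls argument. In Section \ref{slicesection} we use this to find an infinite path which stays far from all large components, and which also avoids a sparse set of defects. Theorem \ref{recoverythm} and Corollary \ref{maincor} are deduced in Section \ref{recoverysection}, and Theorem \ref{FPthm} in Section \ref{FPsection}. The proofs of two technical lemmas are postponed to Section \ref{technicalsection}.

\section{Contacts between large components}\label{contactsection}

\subsection{Sparse sets, cells and contacts}

\begin{definition}
A random set $\cN\subset\Z^k$ is \emph{$\eta$-sparse} if $\Prob{S\subset\cN}\le\eta^{|S|}$ for every finite $S\subset\Z^k$. It is \emph{$\eta$-sparse modulo $h$} if this bound holds whenever $S$ lies in a single coset of $h\Z^k$.
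\end{definition}

The following lemma, proved in Section \ref{technicalsection}, lets us combine sparse sets without knowing how they depend on each other.

\begin{lemma}\label{sparselemma}
Let $\eta\in(0,1)$. A subset of $\Z^k$ which is $\eta$-sparse modulo $h$ is $\eta^{1/h^k}$-sparse. A union of $j$ sets, each of them $\eta$-sparse, is $j\eta^{1/j}$-sparse.
\end{lemma}

Fix $\ell\in\N$. We use a second copy of $\Z^d$, whose points we call \emph{sites}, to index boxes of vertices. For a site $x$, let
$$Q_x:=\ell x+[-2\ell,2\ell]^d,\qquad R_x:=\ell x+[-3\ell,3\ell]^d.$$
Then $Q_y\subset R_x$ whenever $\|x-y\|\le1$. We call $R_x$ a \emph{cell}. Each cell has $b:=(6\ell+1)^d$ vertices, and the cells indexed by a coset of $7\Z^d$ are disjoint.

Throughout this section, $p\in[p_c/2,p_c]$, and all components are those of $\G(p)$. A cell is \emph{full} if every lattice edge with both endpoints in it is open. This has probability $\beta=\beta(p)\ge\beta_0:=(p_c/2)^{db}$. Given $n$, we call a component \emph{large} if it has at least $n$ vertices, and set
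\begin{align*}
W_n&:=\{x: R_x\text{ meets a large component}\},\\
Z_n&:=\{x: R_x\text{ meets two different large components}\}.
\end{align*}
The sites in $Z_n$ are the \emph{contacts}. Finally, for $s\in\N$ and $v\in\Z^3$, let
\begin{equation}\label{eq:boxes}
B_v:=sv+[0,s)^3,\qquad \hat B_v:=sv+[-s,2s)^3,\qquad X_v:=\hat B_v\times[0,s)^{d-3}.
\end{equation}
Thus $X_v$ is a box of $27s^d$ sites. We will prove the following.

\begin{prop}\label{contactprop}
Let $d\ge4$, $\ell\in\N$ and $\gamma,\delta\in(0,1)$. For every sufficiently large $s$ there is $n\in\N$ such that, for all $p\in[p_c/2,p_c]$, the set
$$\big\{v\in\Z^3: |Z_n\cap X_v|\ge\gamma s^{d-2}\big\}$$
is $\delta$-sparse.
\end{prop}

\subsection{Contacts between two given families of components}

Let $Y$ be a finite set of sites lying in one coset of $7\Z^d$. For a finite set $S$ of vertices, let $Y(S)$ be the set of $x\in Y$ such that some vertex of $R_x$ is in the same component as a vertex of $S$. The next lemma is the argument of \cite{AKN,GGR}, with cells in place of edges.

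\begin{lemma}\label{AKNlemma}
Let $S_1,S_2$ be finite sets of vertices, and let $t,V>0$. Then
$$\Prob{S_1\not\leftrightarrow S_2,\ \ |Y(S_1)\cap Y(S_2)|\ge t,\ \ |Y(S_1\cup S_2)|\le V}\le6\exp\left(-\frac{2\beta^2t^2}{9V}\right).$$
\end{lemma}

\begin{proof}
For a finite set $S$, define
$$M(S):=\sum_{x\in Y(S)}\big(\mathbf{1}\{R_x\text{ is full}\}-\beta\big).$$
Explore the components meeting $S$ by processing their vertices one at a time, beginning with those of $S$. To process a vertex, first check whether it lies in a cell $R_x$, $x\in Y$, which has not yet been inspected. If so, \emph{inspect} this cell by revealing all the edges inside it. Then reveal the remaining edges at the vertex, and add its new neighbours in $\G(p)$ to the queue.

The cells are disjoint, and no vertex of a cell is processed before that cell is inspected. So none of the edges inside a cell has been revealed at the moment of its inspection. The inspected cells are exactly those indexed by $Y(S)$. Hence $M(S)$ is the sum of the first $|Y(S)|$ terms of an IID sequence of centred Bernoulli$(\beta)$ variables. By the maximal form of Hoeffding's inequality, for $a>0$,
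\begin{equation}\label{eq:hoeffding}
\Prob{|M(S)|\ge a,\ |Y(S)|\le V}\le2\exp(-2a^2/V).
\end{equation}

Now $Y(S_1\cup S_2)=Y(S_1)\cup Y(S_2)$. If $S_1\not\leftrightarrow S_2$, then no cell indexed by $Y(S_1)\cap Y(S_2)$ is full, since a full cell is connected. Therefore
$$M(S_1)+M(S_2)-M(S_1\cup S_2)=-\beta\,|Y(S_1)\cap Y(S_2)|.$$
On the event in the statement, one of the three terms on the left has modulus at least $\beta t/3$. Applying \eqref{eq:hoeffding} to each of them gives the result.
\end{proof}

\subsection{Contacts between all large components}

When $n$ is very large, few large components meet the cells of $Y$, and we can take a union bound over $S_1$ and $S_2$.

\begin{lemma}\label{listlemma}
Let $K\ge1$ and $\delta\in(0,1)$. The following holds for all sufficiently large $n$, depending only on $d,\ell,K$ and $\delta$. For every $p\in[p_c/2,p_c]$, every $m\in\N$, every set $Y$ in one coset of $7\Z^d$ with $|Y|\le Km$, and all $t,V>0$,
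$$\Prob{|Z_n\cap Y|\ge t,\ |W_n\cap Y|\le V}\le\delta^m+6e^{2m}\exp\left(-\frac{\beta_0^2t^2}{18V}\right).$$
\end{lemma}

\begin{proof}
Let $\Lambda:=\bigcup_{x\in Y}R_x$, so that $|\Lambda|\le bKm$. Choose $\alpha\in(0,1)$ with $(2bK)^\alpha\le e$, and let $k:=\lceil\alpha m\rceil$. If $k$ different large components meet $\Lambda$, then there are $k$ vertices of $\Lambda$ for which the events of lying in a large component occur disjointly. By the BK inequality, this has probability at most
$$\binom{|\Lambda|}{k}\theta_n^k\le\left(\frac{ebK\theta_n}{\alpha}\right)^{k}.$$
By \eqref{eq:thetan}, for large $n$ the bracket is at most $\delta^{1/\alpha}$, and the bound is then at most $\delta^m$.

Suppose instead that fewer than $k$, and so at most $\alpha m$, large components meet $\Lambda$, and that $|Z_n\cap Y|\ge t$ and $|W_n\cap Y|\le V$. If we divide these components between two classes uniformly at random, the cell of each contact in $Y$ meets both classes with probability at least $1/2$. So there is a division for which at least $t/2$ of these cells meet both classes. Choose one vertex of $\Lambda$ from each of the components, and let $S_i$ consist of the vertices chosen from class $i$. Then
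$$S_1\not\leftrightarrow S_2,\qquad |Y(S_1)\cap Y(S_2)|\ge t/2,\qquad |Y(S_1\cup S_2)|\le V.$$
With $z:=1/(2bK)$, the number of pairs of disjoint sets $S_1,S_2\subset\Lambda$ with $|S_1|+|S_2|\le\alpha m$ is at most
$$z^{-\alpha m}(1+2z)^{|\Lambda|}\le(2bK)^{\alpha m}e^m\le e^{2m}.$$
Summing the bound of Lemma \ref{AKNlemma} over these pairs completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{contactprop}}

For a constant $\rho>0$ to be chosen, and for $a\in\{0,\ldots,6\}^d$, define
\begin{align*}
\cD&:=\big\{v: |W_n\cap X_v|>\rho s^d\big\},\\
\cD_a&:=\big\{v\notin\cD: |Z_n\cap X_v\cap(a+7\Z^d)|\ge7^{-d}\gamma s^{d-2}\big\}.
\end{align*}
The set in the proposition is contained in the union of these $7^d+1$ sets. By Lemma \ref{sparselemma}, there is $\delta'=\delta'(d,\delta)\in(0,1)$ such that it suffices to show that each of them is $\delta'$-sparse modulo $4$.

We choose the constants in the following order. First take $\rho$ so small that
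\begin{equation}\label{eq:rhochoice}
6e^2\exp\left(-\frac{\beta_0^2\gamma^2}{18\cdot7^{2d}\rho}\right)\le\frac{\delta'}{2}.
\end{equation}
Next, using \eqref{eq:thetan}, take $n_0$ with $27b\theta_{n_0}/\rho\le\delta'$. Let $s$ be any integer with $s\ge2n_0+6$. Finally take $n\ge n_0$ large enough for Lemma \ref{listlemma}, with $K=27s^d$ and with $\delta'/2$ in place of $\delta$.

Let $S$ be a set of $m\ge1$ points in one coset of $4\Z^3$. The boxes $X_v$, $v\in S$, are at distance greater than $s$ from each other.

If $v\in\cD$, then $|W_{n_0}\cap X_v|>\rho s^d$. By Markov's inequality, the latter event has probability at most $27b\theta_{n_0}/\rho\le\delta'$. It depends only on edges within distance $3\ell+n_0$ of $\ell X_v$, so by the choice of $s$ these events are independent for $v\in S$. Thus $\Prob{S\subset\cD}\le(\delta')^m$.

For $\cD_a$, we apply Lemma \ref{listlemma} with
$$Y=(a+7\Z^d)\cap\bigcup_{v\in S}X_v,\qquad t=7^{-d}\gamma s^{d-2}m,\qquad V=\rho s^dm.$$
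Since $d\ge4$,
$$\frac{t^2}{V}=\frac{\gamma^2s^{d-4}}{7^{2d}\rho}\,m\ge\frac{\gamma^2}{7^{2d}\rho}\,m.$$
So by \eqref{eq:rhochoice}, $\Prob{S\subset\cD_a}\le2(\delta'/2)^m\le(\delta')^m$.\qed

\section{Paths avoiding the large components}\label{slicesection}

A \emph{$*$-path} in $\Z^k$ is a sequence of distinct points in which consecutive points are at distance one in the maximum norm. In this section we prove the following geometric statement. It is important that the sparseness required of $\cN$ does not depend on $\ell$.

\begin{theorem}\label{paththm}
Let $d\ge4$ and $\eta:=10^{-10}$. For every $\ell\in\N$ there exist $p>p_c$ and $n\in\N$ with the following property. Let $\cN\subset\Z^d$ be any $\eta$-sparse set, coupled with the labels in an arbitrary way. Then almost surely there is an infinite $*$-path of sites $x$, each of which satisfies
$$x\notin\cN\qquad\text{and}\qquad Q_x\cap\cL_n(p)=\varnothing.$$
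\end{theorem}

\subsection{Reduction to a subcritical graph}

Fix $\kappa>0$ with $3\kappa^{1/192}\le1/52$. By Lemma \ref{sparselemma}, a union of three subsets of $\Z^3$, each $\kappa$-sparse modulo $4$, is $\frac1{52}$-sparse. Apply Proposition \ref{contactprop} with
$$\gamma=\frac{\kappa}{2\cdot24^{d-3}},\qquad\delta=\kappa,$$
taking $s$ large enough that also $s^34^{-s}\le\kappa$. This fixes $s$ and $n$.

For small $\epsilon>0$, put $p_-:=p_c-\epsilon$ and $p:=p_c+\epsilon$. Let $\cN_\epsilon$ be the set of sites $x$ such that some edge inside $\ell x+[-2\ell-n,2\ell+n]^d$ has its label in $(p_-,p]$. These boxes are disjoint as $x$ ranges over a coset of $(2n+5)\Z^d$, and $\Prob{x\in\cN_\epsilon}\to0$ as $\epsilon\to0$. By Lemma \ref{sparselemma}, we may fix $\epsilon$ so small that $\cN_\epsilon$ is $\eta$-sparse, and $p_c/2\le p_-<p\le1$. The set
$$\cN':=\cN\cup\cN_\epsilon$$
is then $2\sqrt\eta$-sparse.

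If a vertex lies in $\cL_n(p)\setminus\cL_n(p_-)$, then its component in $\G(p_-)$ has fewer than $n$ vertices and is incident to an edge with label in $(p_-,p]$. So
\begin{equation}\label{eq:sprinkle}
x\notin\cN_\epsilon\ \text{ and }\ Q_x\cap\cL_n(p_-)=\varnothing\quad\Longrightarrow\quad Q_x\cap\cL_n(p)=\varnothing.
\end{equation}
For the rest of this section, large components and the contact set $Z_n$ refer to $\G(p_-)$.

\subsection{A random slice}

Let $(\zeta_w)_{w\in\Z^3}$ be IID and uniform on $[0,s/3]^{d-3}$, independent of the labels and of $\cN$. For $u\in\Z^3$, define
$$g(u):=\sum_{w\in\Z^3}\zeta_w\prod_{i=1}^3\Big(1-\Big|\frac{u_i}{s}-w_i\Big|\Big)_+,\qquad \psi(u):=\big(u,\lfloor g(u)\rfloor\big)\in\Z^d,$$
where integer parts are taken in each coordinate. So $g$ is the multilinear interpolation of the values $g(sw)=\zeta_w$. The map $\psi$ is injective, and has the following three properties, in the notation of \eqref{eq:boxes}.
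\begin{itemize}
\item[(i)] It maps $*$-paths to $*$-paths. Indeed, a unit step in one coordinate of $u$ changes each coordinate of $g(u)$ by at most $1/3$.
\item[(ii)] For all $u$ and $x$, we have $\Prob{\psi(u)=x}\le(24/s)^{d-3}$. Indeed, some $\zeta_w$ has coefficient at least $1/8$ in $g(u)$. Given all the others, $g(u)$ is uniform on a cube of side at least $s/24$.
\item[(iii)] We have $\psi(\hat B_v)\subset X_v$, and the restrictions of $\psi$ to the boxes $\hat B_v$ are independent as $v$ ranges over a coset of $4\Z^3$. Indeed, the restriction to $\hat B_v$ involves only those $\zeta_w$ with $w\in v+\{-1,0,1,2\}^3$.
\end{itemize}

We now give each $u\in\Z^3$ one of three colours:
\begin{itemize}
\item $u$ is \emph{red} if $\psi(u)\in Z_n\cup\cN'$;
\item $u$ is \emph{blue} if it is not red, and $Q_{\psi(u)}$ meets a large component;
\item otherwise, $u$ is \emph{white}.
\end{itemize}
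By (i) and \eqref{eq:sprinkle}, Theorem \ref{paththm} will follow if there is almost surely an infinite white $*$-path.

\subsection{Red and blue paths are short}

\begin{lemma}\label{shortlemma}
There are constants $C,c>0$ such that, for all $u\in\Z^3$ and $r\ge1$, the probability that a red $*$-path or a blue $*$-path leads from $u$ to distance $r$ from $u$ is at most $Ce^{-cr}$.
\end{lemma}

\begin{proof}
We begin with blue paths. Let $x,y$ be the images under $\psi$ of consecutive points on such a path. Both $Q_x$ and $Q_y$ meet large components, both lie in $R_x$, and $x$ is not a contact. So they meet one and the same large component, and no other. It follows that a single component of $\G(p_-)$ meets all the boxes along the path. This component has diameter at least $\ell(r-4)$. It also meets $Q_{\psi(u)}$, which lies in a deterministic set whose size does not depend on $u$. Since $p_-<p_c$, the required bound follows from Proposition \ref{classicalprop}(a).

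We turn to red paths. Say that $v\in\Z^3$ is \emph{crossed} if there is a red $*$-path with $s$ points which starts in $B_v$. Such a path stays in $\hat B_v$, and at least half of its points lie in $\psi^{-1}(\cN')$, or at least half lie in $\psi^{-1}(Z_n)$. So if $v$ is crossed, one of the following occurs:
\begin{itemize}
\item[(A)] some $*$-path with $s$ points, starting in $B_v$, has at least $s/2$ points in $\psi^{-1}(\cN')$;
\item[(B)] $|Z_n\cap X_v|\ge\gamma s^{d-2}$;
\item[(C)] $|Z_n\cap X_v|<\gamma s^{d-2}$, but $|\psi^{-1}(Z_n)\cap\hat B_v|\ge s/2$.
\end{itemize}
We claim that each of these defines a set of $v$ which is $\kappa$-sparse modulo $4$. Fix $m$ points $v$ in one coset of $4\Z^3$, so that the boxes $\hat B_v$ are disjoint.

For (A), condition on $\psi$, which is independent of $\cN'$. In each box there are at most $s^326^s$ choices for the path, and $2^s$ choices for a subset of its points. So (A) holds for all $m$ points with probability at most
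$$\Big(s^3\,52^s\,(2\sqrt\eta)^{s/2}\Big)^m\le\big(s^34^{-s}\big)^m\le\kappa^m.$$

For (B), the claim is Proposition \ref{contactprop}.

For (C), condition on the labels. If $|Z_n\cap X_v|<\gamma s^{d-2}$, then by (ii) and (iii) the conditional expectation of $|\psi^{-1}(Z_n)\cap\hat B_v|$ is at most $\gamma\,24^{d-3}s=\kappa s/2$. By Markov's inequality, (C) has conditional probability at most $\kappa$. By (iii), the $m$ events are conditionally independent. This proves the claim.

By the choice of $\kappa$, the set of crossed points is $\frac1{52}$-sparse. Suppose now that $r\ge2s$, and that a red $*$-path leads from $u$ to distance $r$. Each of its points is the start of a subpath with $s$ points, in one direction or the other. So $v$ is crossed whenever the path visits $B_v$. This gives a $*$-path of $j:=\lfloor r/s\rfloor$ crossed points, starting at the index of the box containing $u$. The probability that such a path exists is at most $26^j52^{-j}=2^{-j}$.
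\end{proof}

\subsection{Proof of Theorem \ref{paththm}}

By Lemma \ref{shortlemma} and Borel--Cantelli, there is almost surely an integer $L\ge2$ such that no point $u$ with $\|u\|\ge L$ is joined by a red or a blue $*$-path to a point at distance $\|u\|$ from $u$. For an integer $M>L$, consider the truncated cone
$$\Gamma:=\big\{y\in\R^3: L\le y_1\le M,\ |y_2|\le y_1,\ |y_3|\le y_1\big\}.$$
The map $y\mapsto(y_1,y_2/y_1,y_3/y_1)$ is a homeomorphism from $\Gamma$ to a rectangular box. Let $F_1$, $F_2$ and $F_3$ be the intersections of $\Gamma$ with the unions of the closed unit cubes centred at the white, red and blue points, respectively. By Proposition \ref{hexprop}, for some $i$ a connected subset of $F_i$ joins the $i$th pair of opposite faces of $\Gamma$. So there is a $*$-path of the corresponding colour, whose endpoints $u,u'$ are within distance $1/2$ of points $y,y'$ on these two faces.

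Suppose that $i\in\{2,3\}$, so that we may take $y_i=-y_1$ and $y_i'=y_1'$. Then $L\le\|u\|\le y_1+1/2$, and
$$\|u-u'\|\ge y_1+y_1'-1\ge y_1+1>\|u\|.$$
This contradicts the choice of $L$. Therefore $i=1$.

We have shown that for every $M>L$, a white $*$-path joins the finite set $\{L\}\times\{-L,\ldots,L\}^2$ to the plane $\{u_1=M\}$. By K\"onig's lemma, there is an infinite white $*$-path.\qed

\section{Proof of Theorem \ref{recoverythm}}\label{recoverysection}

We pass from Theorem \ref{paththm} to Theorem \ref{recoverythm} by a standard block argument. Call a site $x$ \emph{good} if both of the following hold:
\begin{itemize}
\item the restriction of $\G'$ to $\ell x+[-\ell,\ell]^d$ has a component $K_x$ of diameter $2\ell$;
\item the restriction of $\G'$ to $Q_x$ has only one component of diameter at least $2\ell$.
\end{itemize}
By Proposition \ref{classicalprop}(b), applied with $r=\ell$ and $r=2\ell$, the probability that $x$ is good tends to one as $\ell\to\infty$. These events are independent as $x$ ranges over a coset of $5\Z^d$. So by Lemma \ref{sparselemma} we can choose $\ell$, depending only on $d$ and $q$, such that the set $\cN$ of sites which are not good is $10^{-10}$-sparse.

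Take $p$ and $n$ from Theorem \ref{paththm}. Since $\cL_n(p)$ is increasing in $p$, we may assume that $p<q$. Almost surely there is an infinite $*$-path of good sites $x$ for which $Q_x$ avoids $\cL_n(p)$. If $x,y$ are consecutive sites on this path, then $K_x$ and $K_y$ both lie in $Q_x$ and have diameter $2\ell$, so they are connected in $\G'$ within $Q_x$. The union of the boxes $Q_x$ along the path therefore contains an infinite connected subgraph of $\G'$, and hence an infinite path. This path avoids $\cL_n(p)$.\qed

\begin{proof}[Proof of Corollary \ref{maincor}]
Part (a) is the case $q=1$ of Theorem \ref{recoverythm}.

For (b), let $\G^\delta$ be an independent percolation with parameter $\delta$, which supplies the reopened edges. Then $\G':=\G(p_c)\cup\G^\delta$ is a percolation with parameter $q:=p_c+\delta(1-p_c)$. For $p>p_c$, the self-destructive configuration contains every edge of $\G'$ with no endpoint in $\Cinf(p)$. By Theorem \ref{recoverythm}, there is $p_0>p_c$ such that $\G'$ has an infinite path avoiding $\Cinf(p_0)$. If the origin lies in the infinite component of $\G'$, then by uniqueness it is joined to this path by a finite path in $\G'$. Since $\theta(p)\to0$, almost surely this finite path avoids $\Cinf(p)$ once $p$ is close enough to $p_c$. Hence $\liminf_{p\downarrow p_c}\theta(p,\delta)\ge\theta(q)$. Conversely, $\theta(p,\delta)\le\theta(p+\delta(1-p))$, which tends to $\theta(q)$ by right-continuity.

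For (c), apply Theorem \ref{recoverythm} with $\G'=\G(q)$, and let $N\ge n$. Every vertex frozen by time $p$ lies in $\cL_n(p)$. With probability tending to one, the infinite path given by the theorem visits $[-N,N]^d$, and so has a segment of diameter $N$ inside $[-2N,2N]^d$. No vertex of this segment is frozen by time $p$. If none were frozen by time $q$, then all its edges would be open at time $q$, giving an unfrozen component of diameter at least $N$. This is impossible.
\end{proof}

\section{Proof of Theorem \ref{FPthm}}\label{FPsection}

We add the freezing times one by one, working backwards towards $p_c$. Theorem \ref{recoverythm} will show that a new, sufficiently early, freezing time has little effect on what happens later.

\subsection{Finitely many freezing times}

Fix $t_1>\cdots>t_k>p_c$ and a set $F\subset\Z^d$. Delete the vertices of $F$, and then freeze the infinite components at the times $t_k,t_{k-1},\ldots,t_1$ in turn. Let $\cH_j^F$ be the subgraph of $\G(t_j)$ induced on the vertices which have been neither deleted nor frozen before time $t_j$. When $F=\varnothing$ we write $\cH_j$, and we let $\tau^k$ be the resulting process with freezing times $\{t_1,\ldots,t_k\}$. The next lemma is proved in Section \ref{technicalsection}.

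\begin{lemma}\label{uniquelemma}
Almost surely, each $\cH_j$ has at most one infinite component.
\end{lemma}

Now let $d\ge4$. For $q>p_c$, let $r(q)\in(p_c,q)$ be a value of $p$ given by Theorem \ref{recoverythm}. Assume that $t_{j+1}\le r(t_j)$ for all $j<k$. Let $\Gamma_j$ be the union of the infinite components of the graph obtained from $\G(t_j)$ by deleting $\Cinf(r(t_j))$. By Theorem \ref{recoverythm}, $\Gamma_j$ is almost surely non-empty.

A vertex frozen at time $t_i$ lies in $\Cinf(t_i)$. So if $F\subset\Cinf(r(t_k))$, then everything removed before time $t_j$ lies in $\Cinf(r(t_j))$, and therefore
\begin{equation}\label{eq:robust}
\Gamma_j\subset\cH_j^F,\qquad 1\le j\le k.
\end{equation}

\begin{lemma}\label{stablelemma}
There are almost surely finite sets $D_k(x)\ni x$, for $x\in\Z^d$, which are translation-equivariant functions of the labels, and have the following property. Suppose $F\subset\Cinf(r(t_k))$ and $F\cap D_k(x)=\varnothing$. Then for every $j\le k$: the vertex $x$ belongs to $\cH_j^F$ if and only if it belongs to $\cH_j$; and if so, its components in these two graphs are either both infinite, or finite and equal.
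\end{lemma}

\begin{proof}
Throughout, $F\subset\Cinf(r(t_k))$. We construct finite sets $E_k(x)\subset E_{k-1}(x)\subset\cdots\subset E_0(x)$ such that, for $j\ge1$,
\begin{equation}\label{eq:certificate}
\text{if }F\cap E_j(x)=\varnothing,\text{ then }x\in\cH_j^F\iff x\in\cH_j.
\end{equation}
We start with $E_k(x):=\{x\}$. Given the sets $E_j(\cdot)$, define a finite set $I\ni x$ as follows.
\begin{itemize}
\item If $x\notin\cH_j$, let $I=\{x\}$.
\item If $x$ lies in a finite component of $\cH_j$, let $I$ consist of this component and its neighbours in the lattice.
\item If $x$ lies in an infinite component of $\cH_j$, then this component contains $\Gamma_j$, by \eqref{eq:robust} and Lemma \ref{uniquelemma}. Let $I$ be the union of the shortest paths in $\cH_j$ from $x$ to $\Gamma_j$.
\end{itemize}
Put $E_{j-1}(x):=\bigcup_{y\in I}E_j(y)$, and suppose that $F$ avoids this set. By \eqref{eq:certificate}, the graphs $\cH_j^F$ and $\cH_j$ agree on $I$. In the first case $x\notin\cH_j^F$. In the second, $x$ has the same component in both graphs. In the third, $x$ is joined to $\Gamma_j$ in $\cH_j^F$, so its component is infinite by \eqref{eq:robust}.

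This is the conclusion of the lemma for the index $j$. It also gives \eqref{eq:certificate} for $j-1$ when $j>1$, since a vertex survives time $t_j$ exactly when it lies in a finite component at that time. We take $D_k(x):=E_0(x)$.
\end{proof}

\subsection{Existence and uniqueness for $d\ge4$}

Take any $t_1\in(p_c,1]$. Given $t_1,\ldots,t_k$, the set $D_k(0)$ is almost surely finite, and $\theta(t)\to0$ as $t\downarrow p_c$. So we can choose $t_{k+1}$ with $p_c<t_{k+1}\le\min\{r(t_k),\,p_c+1/k\}$ and
$$\Prob{\Cinf(t_{k+1})\cap D_k(0)\ne\varnothing}\le2^{-k}.$$
By Borel--Cantelli and translation invariance, almost surely every vertex $x$ satisfies
\begin{equation}\label{eq:eventually}
\Cinf(t_{k+1})\cap D_k(x)=\varnothing
\end{equation}
for all large $k$.

Fix $x$ and such a $k$, and let $k'>k$. From time $t_k$ onwards, $\tau^{k'}$ is the process with $k$ freezing times run on the complement of $F=\{\tau^{k'}<t_k\}\subset\Cinf(t_{k+1})$. By \eqref{eq:eventually} and Lemma \ref{stablelemma}, $\tau^{k'}(x)=\tau^k(x)$. So the sequence $(\tau^k(x))_k$ is eventually constant, and we call its limit $\tau(x)$.

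We check Definition \ref{defnFP} at time $t_j$. Let $\tau(x)\ge t_j$, and take $k\ge j$ satisfying \eqref{eq:eventually}. On every finite box, the alive graph of $\tau^{k'}$ at time $t_j$ agrees with that of $\tau$ for large $k'$. By Lemma \ref{stablelemma} there are two cases.
\begin{itemize}
\item The component of $x$ at time $t_j$ is the same finite set for all $k'\ge k$. Then this is also its component for $\tau$, and $\tau(x)>t_j$.
\item The component is infinite for all $k'\ge k$. Then, for $\tau$, it reaches the boundary of every box around $x$, so it is infinite; and $\tau(x)=t_j$.
\end{itemize}
Thus $\tau$ is a frozen percolation process with freezing times $\{t_1,t_2,\ldots\}$. By \eqref{eq:robust}, the non-empty set $\Gamma_j$ is frozen at time $t_j$.

Finally, let $\sigma$ be any process with these freezing times. From time $t_k$ onwards, it too is the process with $k$ freezing times, run on the complement of $\{\sigma<t_k\}\subset\Cinf(t_{k+1})$. By \eqref{eq:eventually} and Lemma \ref{stablelemma}, $\sigma(x)=\tau^k(x)$ for all large $k$. Hence $\sigma=\tau$.

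\subsection{Non-existence for $d=2$}

We follow the argument of Benjamini and Schramm. Almost surely, $\G(p_c)$ contains an infinite sequence of disjoint circuits surrounding the origin \cite[\S11.7]{Grimmett}, and $\Cinf(t_j)\ne\varnothing$ for all $j$. Suppose that a process $\tau$ exists.

If $\{x,y\}$ is an edge of $\G(p_c)$, then $\tau(x)=\tau(y)$. Otherwise, at the earlier of these times, both vertices would be alive and in the same component. So $\tau$ is constant on each circuit. An infinite component frozen at time $t_j$ meets all but finitely many of the circuits, so this can happen for at most one $j$. For large $i$, nothing is therefore frozen at or before time $t_i$. But then $\Cinf(t_i)$ is alive at time $t_i$ and is not frozen, contradicting Definition \ref{defnFP}.\qed

\section{Proofs of technical lemmas}\label{technicalsection}

\subsection{Proof of Lemma \ref{sparselemma}}

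A finite set $S\subset\Z^k$ has at least $|S|/h^k$ points in some coset of $h\Z^k$, which gives the first statement. If $S\subset\cN_1\cup\cdots\cup\cN_j$, then $S$ has a partition into sets $S_i\subset\cN_i$. There are $j^{|S|}$ possible partitions. Each has a part of size at least $|S|/j$, and so occurs with probability at most $\eta^{|S|/j}$.\qed

\subsection{Proof of Lemma \ref{uniquelemma}}

We use the argument of Burton and Keane \cite{BurtonKeane}. The local modification needs some care, because changing labels also changes what was frozen earlier.

Fix $j$, with the convention $t_{k+1}=0$ in this proof. For $i>j$, let $K_i$ be the union of the infinite components of $\cH_i$. Given a box $\Lambda$, set $P_{k+1}:=\Lambda$. For $i=k,\ldots,j+1$ in turn, let $P_i$ be the union of $P_{i+1}$ with the finite components of the graph $K_i\setminus P_{i+1}$. Each of these components is adjacent to $P_{i+1}$. So $P:=P_{j+1}$ is finite, and is connected in the lattice.

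Now give every edge with an endpoint in $P$ a new label, chosen uniformly from $(t_{j+1},t_j]$. The vertices of $P$ are then isolated up to time $t_{j+1}$. We claim that for each $i>j$, the set frozen at time $t_i$ is now $K_i\setminus P$.

Suppose that this holds at the earlier times. Then the new alive graph at time $t_i$ consists of $\cH_i\setminus P$ and the isolated vertices of $P$. The vertices of $P\setminus P_i$ were originally frozen after time $t_i$, so $K_i\setminus P=K_i\setminus P_i$. By construction, all components of this graph are infinite. The other components of $\cH_i\setminus P$ are finite, and the claim follows by induction.

The new alive graph at time $t_j$ is therefore obtained from $\cH_j$ by adding the vertices of $P$, together with all lattice edges between $P$ and $P\cup\cH_j$. There are countably many possibilities for $P$, and relabelling a fixed finite set of edges in this way gives a law absolutely continuous with respect to the original one. So any property which the modified graph has with positive probability also holds for $\cH_j$ with positive probability.

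By ergodicity, the number of infinite components of $\cH_j$ is almost surely constant. If it is finite and at least two, take $\Lambda$ so large that it meets all of them with positive probability. The modification then leaves exactly one, which is a contradiction.

If the number is infinite, take $\Lambda$ meeting three of them with positive probability. We obtain a fixed finite set $P$ which, with positive probability, is connected in $\cH_j$ and is adjacent in $\cH_j$ to at least three infinite components of $\cH_j\setminus P$. A box of side $L$ contains order $L^d$ disjoint translates of $P$, so the expected number with this property has order $L^d$. Contracting each of these translates to a point produces a trifurcation. By the counting lemma of \cite{BurtonKeane}, the number of trifurcations is at most the size of the boundary of the box, which has order $L^{d-1}$. This is again a contradiction.\qed

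\begin{thebibliography}{99}

\bibitem{ADKS} D.~Ahlberg, H.~Duminil-Copin, G.~Kozma and V.~Sidoravicius. Seven-dimensional forest fires. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 51, 2015.

\bibitem{AST} D.~Ahlberg, V.~Sidoravicius and J.~Tykesson. Bernoulli and self-destructive percolation on non-amenable graphs. \emph{Electron. Commun. Probab.}, 19, 2014.

\bibitem{AKN} M.~Aizenman, H.~Kesten and C.~M. Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.}, 111, 1987.

\bibitem{Aldous} D.~J. Aldous. The percolation process on a tree where infinite clusters are frozen. \emph{Math. Proc. Cambridge Philos. Soc.}, 128, 2000.

\bibitem{BB} J.~van den Berg and R.~Brouwer. Self-destructive percolation. \emph{Random Structures Algorithms}, 24, 2004.

\bibitem{BLN} J.~van den Berg, B.~N.~B. de Lima and P.~Nolin. A percolation process on the square lattice where large finite clusters are frozen. \emph{Random Structures Algorithms}, 40, 2012.

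\bibitem{BT} J.~van den Berg and B.~T\'oth. A signal-recovery system: asymptotic properties, and construction of an infinite-volume process. \emph{Stochastic Process. Appl.}, 96, 2001.

\bibitem{BDNS} B.~Bock, M.~Damron, C.~M. Newman and V.~Sidoravicius. Percolation of finite clusters and shielded paths. \emph{J. Stat. Phys.}, 179, 2020.

\bibitem{BurtonKeane} R.~M. Burton and M.~Keane. Density and uniqueness in percolation. \emph{Comm. Math. Phys.}, 121, 1989.

\bibitem{FF} H.~Federer and W.~H. Fleming. Normal and integral currents. \emph{Ann. of Math.}, 72, 1960.

\bibitem{FvdH} R.~Fitzner and R.~van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. \emph{Electron. J. Probab.}, 22, 2017.

\bibitem{Gale} D.~Gale. The game of Hex and the Brouwer fixed-point theorem. \emph{Amer. Math. Monthly}, 86, 1979.

\bibitem{GGR} A.~Gandolfi, G.~Grimmett and L.~Russo. On the uniqueness of the infinite cluster in the percolation model. \emph{Comm. Math. Phys.}, 114, 1988.

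\bibitem{Grimmett} G.~Grimmett. \emph{Percolation}. Springer, second edition, 1999.

\bibitem{GHK} G.~R. Grimmett, A.~E. Holroyd and G.~Kozma. Percolation of finite clusters and infinite surfaces. \emph{Math. Proc. Cambridge Philos. Soc.}, 156, 2014.

\bibitem{Kiss} D.~Kiss. Frozen percolation in two dimensions. \emph{Probab. Theory Related Fields}, 163, 2015.

\bibitem{KMS} D.~Kiss, I.~Manolescu and V.~Sidoravicius. Planar lattices do not recover from forest fires. \emph{Ann. Probab.}, 43, 2015.

\bibitem{KN} G.~Kozma and A.~Nachmias. Arm exponents in high dimensional percolation. \emph{J. Amer. Math. Soc.}, 24, 2011.

\bibitem{OpenAI} OpenAI. No percolation at criticality on quasi-transitive graphs. Preprint, \url{https://github.com/openai/math}, 2026.

\bibitem{Rath} B.~R\'ath. Mean field frozen percolation. \emph{J. Stat. Phys.}, 137, 2009.

\bibitem{RSS} B.~R\'ath, J.~M. Swart and M.~Sz\H{o}ke. A phase transition between endogeny and nonendogeny. \emph{Electron. J. Probab.}, 27, 2022.

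\bibitem{RSY} B.~R\'ath, M.~Sz\H{o}ke and D.~Yeo. The window process of slightly subcritical frozen percolation. arXiv:2610.37320, 2026.

\bibitem{Yeo} D.~Yeo. Frozen percolation on inhomogeneous random graphs. arXiv preprint, 2018.

\end{thebibliography}

\end{document}
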